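\documentclass[11pt, reqno]{amsart}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}

\title{Nonscattering solutions of the critical wave equation from data on the time axis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, elementary proof of the theorem of Donninger and Krieger that the equation
$(-\partial_t^2+\Delta)u+u^5=0$ in $\R^{1+3}$ has solutions which stay close to
\[ t^{\frac{\mu}{2}}W(t^\mu x),\qquad W(x)=(1+\tfrac13|x|^2)^{-\frac12}, \]
for all large times. We prescribe $u(t,0)=t^{\mu/2}$ and use the radius as the evolution
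variable. The proof needs only d'Alembert's formula, Picard iteration and Gronwall's inequality.
It applies to every $\mu>-1$, not just to small $|\mu|$, and the solutions it produces are smooth.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with real-valued solutions of the focusing quintic wave equation
\begin{equation}
\label{eq:main}
(-\partial_t^2+\Delta)u(t,x)+u(t,x)^5=0,\qquad x\in\R^3.
\end{equation}
A solution on a time interval $I$ is of \emph{energy class} if
$(u,\partial_t u)\in C(I,\dot H^1\times L^2(\R^3))$ and $u\in L^5_{\mathrm{loc}}(I,L^{10}(\R^3))$.
The ground state $W(x)=(1+\frac13|x|^2)^{-\frac12}$ is a static solution, and so are its rescalings
$W_\lambda(x):=\lambda^{\frac12}W(\lambda x)$, $\lambda>0$.
We prove that there are solutions which drift along this family at a prescribed rate.

\begin{theorem}
\label{thm:main}
Let $\mu>-1$ and $\delta>0$. For every sufficiently large $t_0\geq 1$, Eq.~\eqref{eq:main} has a
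radial energy class solution $u\in C^\infty(\R\times\R^3)$ such that, with
\[ u(t,x)=t^{\frac{\mu}{2}}W(t^\mu x)+\eta(t,x) \]
and $B_t:=\{x\in\R^3:|x|<t\}$, we have
\begin{align*}
\|\partial_t u(t,\cdot)\|_{L^2(\R^3\setminus B_t)}+\|\nabla u(t,\cdot)\|_{L^2(\R^3\setminus B_t)}&\leq\delta,\\
\|\partial_t\eta(t,\cdot)\|_{L^2(B_t)}+\|\nabla\eta(t,\cdot)\|_{L^2(B_t)}&\leq\delta
\end{align*}
for all $t\geq t_0$.
\end{theorem}

For sufficiently small $|\mu|$, with $u$ defined for $t\geq t_0$ and of energy class regularity,
this is the main theorem of Donninger and Krieger \cite[Theorem 1.1]{DK13}.
They expected smoothness to hold and the range to extend down to $\mu>-1$.
Our purpose is to simplify the proof, and the stronger statement requires no additional idea.

Let us place the result in context. Below the energy of $W$, Kenig and Merle \cite{KM08} showed that
solutions either scatter or blow up in finite time. Duyckaerts, Kenig and Merle \cite{DKM13} proved
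that every radial solution which is global in forward time is asymptotically the sum of a free wave
and finitely many solitons $\pm W_{\lambda_j(t)}$ with $t\lambda_j(t)\to\infty$.
Thus Theorem \ref{thm:main} covers all powers of $t$ which that classification allows.
For nonradial solutions the shape of the soliton can drift as well, see
Chen, Holmer and Shen \cite{CHS26}.

The proof in \cite{DK13} extends the method which Krieger, Schlag and Tataru \cite{KST09} devised for
finite time blowup. It adds two corrections to $W_{\lambda(t)}$, develops the distorted Fourier
transform of the linearized operator, estimates the resulting singular integrals, and recovers
initial data from the profile decomposition of \cite{BG99}.
The closest later work known to us is by Pillai \cite{Pil21}. He treats a symbol class of scales,
which includes small powers and oscillating functions, and he identifies the radiation. His proof
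combines matched asymptotic expansions with the distorted Fourier transform, and it needs
$t\lambda'/\lambda$ to be small. In related constructions of finite time blowup, Jendrej
\cite{Jen17} (in five dimensions) and Kadar \cite{Kad26} use modulation and energy estimates
instead of Fourier analysis. All these arguments evolve in $t$, so they have to control the negative
eigenvalue and the scaling mode of the linearized operator.

We evolve in $r=|x|$. For radial $u$, the function $w=ru$ satisfies
\[ \partial_r^2w-\partial_t^2w=-ru^5,\qquad w(t,0)=0,\quad \partial_rw(t,0)=u(t,0). \]
This is a one-dimensional Cauchy problem whose only datum is $u(\cdot,0)$.
Since $W_\lambda(0)=\lambda^{\frac12}$, we can impose the scale through the datum.
In this direction the potential $5W_\lambda^4$ is harmless, because
$\int_0^\infty rW_\lambda(r)^4\,dr$ is finite and independent of $\lambda$.
No spectral theory, coercivity, modulation, refined ansatz or compactness argument is needed.

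Exchanging space and time in one dimension is a classical device. In control theory it was used by
Cirin\`a \cite{Cir69} and Zuazua \cite{Zua93}; for the problem of producing a prescribed boundary
trace see Li \cite{Li10} and Sara\c{c} and Zuazua \cite{SZ21}.
The substitution $w=ru$, integration along characteristics and truncation of the nonlinearity are
also standard. What appears to be new is the use of these tools to construct solitons with a
prescribed scale. The proof does not rely on any of the results quoted above.

\subsection{A roadmap of the proof}
There are three steps.
\begin{enumerate}
\item We extend $\lambda(t)=t^\mu$ from $t\geq t_0$ to all $t\in\R$ and write
$u=W_{\lambda(t)}+\eta$ with $\eta(t,0)=0$. Inside the nonlinearity we truncate $\eta$ at height
$\langle r\rangle^{-\gamma}$, where $\gamma$ is slightly larger than $\frac12$.
The result is a Volterra equation with a Lipschitz nonlinearity, which has a global solution.

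\item We estimate this solution pointwise. Roughly speaking, we use Gronwall's inequality for
$r\leq |t|/2$ and integrate along characteristics for $r\geq |t|/2$.

\item For large $t_0$ the estimates show that $|\eta|$ stays below the truncation height, so $u$
solves Eq.~\eqref{eq:main}. Squaring and integrating them gives Theorem \ref{thm:main}.
\end{enumerate}

\subsection{Notation}
We fix $\mu>-1$ and a number $\gamma$ with
\[ \tfrac12<\gamma<\min\{1,1+\tfrac{\mu}{2}\}. \]
The parameter $t_0\geq1$ is chosen at the end, and we put
\[ \varepsilon:=t_0^{-\kappa},\qquad \kappa:=\min\{1+\tfrac{\mu}{2}-\gamma,\ 4\gamma-2\}>0. \]
The constants in $\lesssim$ and $\simeq$ may depend on $\mu$ and $\gamma$, but \emph{never on $t_0$}.
Radial functions are regarded as functions of $(t,r)\in\R^2$ which are even in $r$, and all
estimates are stated for $r\geq0$. We write $\langle r\rangle:=\sqrt{1+r^2}$ and
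\[ \Box:=-\partial_t^2+\partial_r^2+\tfrac2r\partial_r,\qquad
\partial_\pm:=\partial_r\pm\partial_t,\qquad
|\partial f|:=|\partial_tf|+|\partial_rf|=\max_\pm|\partial_\pm f|. \]
Then
\begin{equation}
\label{eq:basic}
r\Box f=\partial_+\partial_-(rf),\qquad r|\partial f|\leq|f|+|\partial(rf)|.
\end{equation}

\section{Construction of a solution to a truncated equation}

\subsection{The approximate solution}
Fix a smooth function $\rho_1:\R\to[\frac12,\infty)$ with $|\rho_1'|\leq1$ and $\rho_1(t)=|t|$ for
$|t|\geq1$, for instance a mollification of $\max\{|t|,\frac34\}$.
Then $\rho(t):=t_0\rho_1(t/t_0)$ equals $t$ for $t\geq t_0$, and on all of $\R$ we have
\[ \rho(t)\geq\max\{|t|,\tfrac12t_0\},\qquad|\rho'|\leq1,\qquad|\rho''|\lesssim\rho^{-1}. \]
Hence $\lambda:=\rho^\mu$ satisfies
\begin{equation}
\label{eq:lambda}
\rho|\lambda'|+\rho^2|\lambda''|\lesssim\lambda,\qquad
\lambda^{-\frac12}\lesssim\varepsilon\rho^{1-\gamma}.
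\end{equation}
Our approximate solution is the uncorrected soliton
\[ U(t,r):=W_{\lambda(t)}(r)=\left(\lambda(t)^{-1}+\tfrac13\lambda(t)r^2\right)^{-\frac12}. \]
From this formula and Eq.~\eqref{eq:lambda} we read off
\begin{equation}
\label{eq:U}
r|\partial_rU|+\rho|\partial_tU|+\rho^2|\partial_t^2U|\lesssim U,\qquad
rU\leq\sqrt3\,\lambda^{-\frac12}\lesssim\varepsilon\rho^{1-\gamma}.
\end{equation}
Since $\Box U=-\partial_t^2U-U^5$, the function $u=U+\eta$ solves Eq.~\eqref{eq:main} if and only if
\begin{equation}
\label{eq:eta}
\Box\eta=\partial_t^2U-\left[(U+\eta)^5-U^5\right].
\end{equation}

\subsection{The solution operator}
We invert $\Box$ with zero data on the axis $r=0$. For $G\in C(\R^2)$ set
\begin{equation}
\label{eq:S}
\mc SG(t,r):=\frac1{2r}\int_0^r\int_{t-(r-s)}^{t+(r-s)}sG(t',s)\,dt'ds
=\frac{r^2}{2}\int_0^1\int_{\theta-1}^{1-\theta}\theta\,G(t+ry,r\theta)\,dy\,d\theta,
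\end{equation}
where the second expression defines $\mc SG(t,0)=0$.

\begin{lemma}
\label{lem:S}
Let $k\geq0$ and let $G\in C^k(\R^2)$ be even in $r$. Then $\mc SG$ is even in $r$, belongs to
$C^{k+1}(\R^2)$, and satisfies
\begin{align}
\label{eq:char}
\partial_\pm(r\mc SG)(t,r)&=\int_0^rsG(t\pm(r-s),s)\,ds,\\
\label{eq:Sbound}
|\mc SG(t,r)|+|\partial(r\mc SG)(t,r)|&\leq2\int_0^rs\max_{|t'-t|\leq r-s}|G(t',s)|\,ds.
\end{align}
If $k\geq1$, then $\Box\mc SG=G$ for $r>0$.
\end{lemma}

\begin{proof}
The second expression in Eq.~\eqref{eq:S} is continuous and even in $r$.
Multiplying the first one by $r$ and differentiating gives Eq.~\eqref{eq:char}.
The bound \eqref{eq:Sbound} follows, since the $t'$-interval in Eq.~\eqref{eq:S} has length at most
$2r$. For $r\neq0$, Eq.~\eqref{eq:char} can be rewritten as
\[ \partial_\pm\mc SG(t,r)=r\int_0^1\theta\,G(t\pm r(1-\theta),r\theta)\,d\theta
-\frac r2\int_0^1\int_{\theta-1}^{1-\theta}\theta\,G(t+ry,r\theta)\,dy\,d\theta. \]
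The right-hand side belongs to $C^k(\R^2)$, so $\mc SG\in C^{k+1}(\R^2)$.
For the last claim, apply $\partial_\mp$ to Eq.~\eqref{eq:char} and use Eq.~\eqref{eq:basic}.
\end{proof}

\subsection{The truncated equation}
For a function $\eta=\eta(t,r)$ define
\[ \bar\eta:=\max\left\{-\langle r\rangle^{-\gamma},\min\{\eta,\langle r\rangle^{-\gamma}\}\right\},
\qquad N(\eta):=(U+\bar\eta)^5-U^5. \]
By the mean value theorem we have, pointwise,
\begin{equation}
\label{eq:Lip}
N(0)=0,\qquad|N(\eta)-N(\tilde\eta)|\leq V|\eta-\tilde\eta|,\qquad
V:=5\left(U+\langle r\rangle^{-\gamma}\right)^4.
\end{equation}

\begin{lemma}
\label{lem:exist}
For every $t_0\geq1$ there is a function $\eta\in C^1(\R^2)$, even in $r$, such that
\begin{equation}
\label{eq:fix}
\eta=\mc S\left(\partial_t^2U-N(\eta)\right).
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta_0:=0$ and $\eta_{n+1}:=\mc S(\partial_t^2U-N(\eta_n))$. Fix $L>0$ and put
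\[ d_n(r):=\max_{|t|\leq L-r}|\eta_{n+1}(t,r)-\eta_n(t,r)|,\qquad0\leq r\leq L. \]
Since $V$ is locally bounded, Eqs.~\eqref{eq:Sbound} and \eqref{eq:Lip} give
$d_{n+1}(r)\leq K\int_0^rd_n(s)\,ds$ with a constant $K=K(L,t_0)$.
Thus $d_n\leq\frac{(KL)^n}{n!}\max d_0$, and $\eta_n$ converges locally uniformly to a continuous,
even solution of Eq.~\eqref{eq:fix}. It is $C^1$ by Lemma \ref{lem:S}.
\end{proof}

From now on $\eta$ denotes this function, and we set $u:=U+\eta$ and $w:=ru$.

\section{Pointwise estimates}

The estimates in this section hold for every $t_0\geq1$. We split the half-plane $r\geq0$ along the
timelike curve $2r=\rho(t)$.

\subsection{Estimates near the center}
In the inner region, $\eta(t,r)$ depends only on times at which the scale is comparable to
$\lambda(t)$. This is what makes Gronwall's inequality sufficient.

\begin{lemma}
\label{lem:in}
For all $t\in\R$ and $0\leq2r\leq\rho(t)$ we have
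\[ |\eta(t,r)|+|\partial(r\eta)(t,r)|\lesssim\varepsilon\rho(t)^{-\gamma}. \]
\end{lemma}

\begin{proof}
Fix $T\in\R$ and let $R:=\frac12\rho(T)$. For $|t-T|\leq R$ we have $R\leq\rho(t)\leq3R$, and hence
$\lambda(t)\simeq\lambda(T)$ by Eq.~\eqref{eq:lambda}. For such $t$ and all $r\geq0$, the formula for
$U$ and Eq.~\eqref{eq:U} yield
\[ V(t,r)\lesssim V(T,r),\qquad r|\partial_t^2U(t,r)|\lesssim\varepsilon R^{-1-\gamma}. \]
Consider the continuous function
\[ M(r):=\max_{|t-T|\leq R-r}\big(|\eta(t,r)|+|\partial(r\eta)(t,r)|\big),\qquad0\leq r\leq R. \]
We apply Eq.~\eqref{eq:Sbound} to Eq.~\eqref{eq:fix} and use $|N(\eta)|\leq V|\eta|$ to obtain
\[ M(r)\lesssim\varepsilon R^{-\gamma}+\int_0^rsV(T,s)M(s)\,ds. \]
The substitution $\sigma=\lambda(T)s$ and the condition $4\gamma>2$ show that
\[ \int_0^\infty sV(T,s)\,ds\lesssim\int_0^\infty\sigma W(\sigma)^4\,d\sigma
+\int_0^\infty s\langle s\rangle^{-4\gamma}\,ds\lesssim1, \]
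uniformly in $T$ and $t_0$. Gronwall's inequality therefore gives
$M(r)\lesssim\varepsilon R^{-\gamma}$ for $0\leq r\leq R$, which contains the claim at $t=T$.
\end{proof}

\subsection{Estimates away from the center}
In the outer region we estimate $u$ itself. There the truncation makes the whole nonlinearity small
and integrable along characteristics.

\begin{lemma}
\label{lem:out}
For all $t\in\R$ and $2r\geq\rho(t)$ we have
\[ |\partial_\pm w(t,r)|\lesssim\varepsilon\rho(t\pm r)^{-\gamma},\qquad
U(t,r)+|u(t,r)|\lesssim\varepsilon r^{-\gamma}. \]
\end{lemma}

\begin{proof}
The bound for $U$ follows from Eq.~\eqref{eq:U}, because $\gamma<1$ and $\rho(t)\leq2r$.
We also have $|\bar\eta|\leq r^{-\gamma}$ and $r\geq\frac14t_0$. Thus $F:=r(U+\bar\eta)^5$ satisfies
\begin{equation}
\label{eq:F}
|F(t,r)|\lesssim r^{2-4\gamma}\,r^{-1-\gamma}\lesssim\varepsilon r^{-1-\gamma}
\qquad\text{if }2r\geq\rho(t).
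\end{equation}
On the dividing curve, Eq.~\eqref{eq:U} gives $|\partial(rU)|\lesssim U$.
Together with Lemma \ref{lem:in} this shows
\begin{equation}
\label{eq:curve}
|u(t,r)|+|\partial w(t,r)|\lesssim\varepsilon r^{-\gamma}\qquad\text{if }2r=\rho(t).
\end{equation}

Now fix $(t,r)$ with $2r\geq\rho(t)$, choose a sign, and put $y:=t\pm r$.
Along the characteristic $s\mapsto(y\mp s,s)$, the derivative of $\partial_\pm(r\eta)$ is
$s(\partial_t^2U-N(\eta))$, by Eqs.~\eqref{eq:char} and \eqref{eq:fix}.
The derivative of $\partial_\pm(rU)$ is $s\Box U=-s(\partial_t^2U+U^5)$. Adding the two, we find
\begin{equation}
\label{eq:transport}
\frac{d}{ds}\big[(\partial_\pm w)(y\mp s,s)\big]=-F(y\mp s,s).
\end{equation}
The function $s\mapsto2s-\rho(y\mp s)$ is strictly increasing, negative at $s=0$ and nonnegative at
$s=r$. Let $s_0\in(0,r]$ be its zero. The characteristic lies in the outer region for $s\geq s_0$,
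and $\rho(y)\leq\rho(y\mp s_0)+s_0=3s_0$. Integrating Eq.~\eqref{eq:transport} from $s_0$ to $r$ and
using Eqs.~\eqref{eq:F} and \eqref{eq:curve}, we get
\[ |\partial_\pm w(t,r)|\lesssim\varepsilon s_0^{-\gamma}+\varepsilon\int_{s_0}^\infty s^{-1-\gamma}\,ds
\lesssim\varepsilon\rho(y)^{-\gamma}. \]

To bound $u$, we integrate $\partial_rw=\frac12(\partial_+w+\partial_-w)$ at fixed $t$ from
$\frac12\rho(t)$ to $r$. Since $|t|\leq\rho(t)\leq2r$ and $\rho(y)\geq|y|$, this yields
\[ r|u(t,r)|=|w(t,r)|\lesssim\varepsilon\rho(t)^{1-\gamma}+\varepsilon\int_{-3r}^{3r}|y|^{-\gamma}\,dy
\lesssim\varepsilon r^{1-\gamma}. \qedhere \]
\end{proof}

\section{The exact solution}

\subsection{Removal of the truncation}
We now use that $\varepsilon\to0$ as $t_0\to\infty$.

\begin{proposition}
\label{prop:exact}
If $t_0$ is sufficiently large, then $(t,x)\mapsto u(t,|x|)$ is a smooth energy class solution of
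Eq.~\eqref{eq:main} on $\R\times\R^3$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:in} and \ref{lem:out} and $\rho\geq\frac12$, we have everywhere
\[ |\eta(t,r)|\lesssim\varepsilon\max\{\rho(t),2r\}^{-\gamma}\lesssim\varepsilon\langle r\rangle^{-\gamma}. \]
The implicit constant does not depend on $t_0$, so $\bar\eta=\eta$ when $t_0$ is large.
Eq.~\eqref{eq:fix} then reads
\[ \eta=\mc S\left(\partial_t^2U+U^5-(U+\eta)^5\right). \]
By Lemma \ref{lem:S} and induction, $\eta$ belongs to $C^\infty(\R^2)$, and it solves
Eq.~\eqref{eq:eta} for $r>0$.

If $f\in C^\infty(\R^2)$ is even in $r$, then
$r^{-1}\partial_rf=\int_0^1(\partial_r^2f)(t,\theta r)\,d\theta$ is again smooth and even, and
$\partial_{x_j}[f(t,|x|)]=x_j(r^{-1}\partial_rf)(t,|x|)$. By induction, $f(t,|x|)$ is smooth on
$\R\times\R^3$. Hence $u$ is a smooth solution of Eq.~\eqref{eq:main}, including at $x=0$.

Finally, let $I$ be a compact interval. For $t\in I$ and large $r$ we have $2r\geq\rho(t)$ and
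$\rho(t\pm r)\geq\frac12r$. Thus Lemma \ref{lem:out} and Eq.~\eqref{eq:basic} give
\[ |u(t,r)|\leq K\langle r\rangle^{-\gamma},\qquad|\partial u(t,r)|\leq K\langle r\rangle^{-1-\gamma}
\qquad(t\in I,\ r\geq0) \]
with $K=K(I,t_0)$. As $\gamma>\frac12$, the first majorant lies in $L^6\cap L^{10}(\R^3)$ and the
second in $L^2(\R^3)$. By dominated convergence, $u$ is of energy class.
\end{proof}

\subsection{Energy estimates}
It remains to integrate the pointwise bounds.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ be as in Proposition \ref{prop:exact} and let $t\geq t_0$. Then $\rho(t)=t$ and
$U(t,r)=t^{\frac\mu2}W(t^\mu r)$, so $\eta$ is the function in the theorem.
Recall that $2\gamma>1$. By Eq.~\eqref{eq:basic} and Lemmas \ref{lem:in} and \ref{lem:out},
\begin{align*}
\int_0^{t/2}|\partial\eta(t,r)|^2r^2\,dr&\lesssim\varepsilon^2t^{1-2\gamma}\leq\varepsilon^2,\\
\int_{t/2}^\infty|\partial u(t,r)|^2r^2\,dr&\lesssim\varepsilon^2\int_\R\rho(y)^{-2\gamma}\,dy
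+\varepsilon^2\int_{t/2}^\infty r^{-2\gamma}\,dr\lesssim\varepsilon^2.
\end{align*}
For $\frac12t\leq r\leq t$, Eq.~\eqref{eq:U} gives
$r|\partial U|\lesssim U\lesssim\varepsilon t^{-\gamma}$. Therefore
\[ \int_{t/2}^t|\partial\eta(t,r)|^2r^2\,dr
\lesssim\int_{t/2}^t\left(|\partial u(t,r)|^2+|\partial U(t,r)|^2\right)r^2\,dr\lesssim\varepsilon^2. \]
Both quantities in Theorem \ref{thm:main} are thus at most $Ct_0^{-\kappa}$, with $C$ independent of
$t$ and $t_0$. This is at most $\delta$ once $t_0$ is large.
\end{proof}

\subsection{Radiation and other rates}
The proof of Theorem \ref{thm:main} is complete. We add two by-products, which correspond to
results that Pillai \cite{Pil21} obtained for small $t\lambda'/\lambda$.
The first says that, apart from a free wave, the error tends to zero.

\begin{corollary}
\label{cor:rad}
For the solution constructed above there is a finite energy solution $v$ of $\Box v=0$ such that,
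for $t\geq t_0$,
\[ \|\nabla(u-U-v)(t,\cdot)\|_{L^2(\R^3)}+\|\partial_t(u-v)(t,\cdot)\|_{L^2(\R^3)}
\lesssim\varepsilon t^{\frac12-\gamma}. \]
\end{corollary}

\begin{proof}
By Eqs.~\eqref{eq:F} and \eqref{eq:transport}, the limit $g(y):=\lim_{s\to\infty}(\partial_-w)(y+s,s)$
exists locally uniformly, and
\[ |\partial_-w(t,r)-g(t-r)|\lesssim\varepsilon r^{-\gamma}\qquad\text{if }2r\geq\rho(t). \]
Lemma \ref{lem:out} gives $|g|\lesssim\varepsilon\rho^{-\gamma}$. The free wave
$v(t,r):=\frac1{2r}\int_{t-r}^{t+r}g(y)\,dy$ satisfies $\partial_\pm(rv)=g(t\pm r)$, and
$|v|\lesssim\varepsilon(t+r)^{-\gamma}$ for $t\geq t_0$. In particular, it has finite energy.
For $t\geq t_0$, Eqs.~\eqref{eq:basic} and \eqref{eq:U} and Lemmas \ref{lem:in} and \ref{lem:out}
now yield
\begin{align*}
r\left(|\partial\eta|+|\partial v|+|\partial_tU|\right)&\lesssim\varepsilon t^{-\gamma}
&&\text{if }r\leq\tfrac12t,\\
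r\left(|\partial(u-v)|+|\partial_rU|\right)&\lesssim\varepsilon r^{-\gamma}
&&\text{if }r\geq\tfrac12t.
\end{align*}
The claim follows by squaring and integrating in $r$.
\end{proof}

\begin{remark}
The only estimates on $\lambda$ that we used are those in Eq.~\eqref{eq:lambda}.
They also hold for $\lambda=\ell\circ\rho$ whenever $\ell:[\frac12,\infty)\to(0,\infty)$ is smooth and
\[ t|\ell'(t)|+t^2|\ell''(t)|\leq C\ell(t),\qquad\ell(t)\geq ct^\mu \]
for some $C,c>0$ and $\mu>-1$. Hence Theorem \ref{thm:main} and Corollary \ref{cor:rad} remain true
with $W_{\ell(t)}$ in place of $W_{t^\mu}$ and with constants depending on $\ell$.
No smallness of $C$ is required.
\end{remark}

\end{document}
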